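\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tQ}{\widetilde{\mathcal Q}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\title{Complex geodesics for the Carath\'eodory metric on Teichm\"uller spaces: a counterexample and a classification}
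\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kra showed that the Carath\'eodory and Teichm\"uller metrics agree on the Teichm\"uller disk of a quadratic differential whose zeros away from the punctures have even order. Gekhtman and Markovic conjectured the converse. We show that the conjecture is false: the disk of the ornithorynque, which has three simple zeros, is a holomorphic retract of $\T_{1,3}$. We then prove that this is the only counterexample in genus one, and that the conjecture holds in genus two and in every genus at least five, with any number of punctures. In genus three and four it holds outside three explicit families of cyclic covers, which we leave undecided.
\end{abstract}

\section{Introduction}
Let $\T=\T_{g,n}$ be the Teichm\"uller space of genus $g$ surfaces with $n$ punctures, and let $\H$ be the upper half-plane. A nonzero integrable quadratic differential $\phi$ generates a Teichm\"uller disk $\tau^\phi:\H\to\T$. The disk is a {\em holomorphic retract} if $F\circ\tau^\phi=\id_\H$ for some holomorphic $F:\T\to\H$. This happens exactly when the Carath\'eodory and Teichm\"uller metrics agree on the disk \cite[Lemma 1.3]{GM}.

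Call a zero {\em unmarked} if it is not at a puncture. Kra \cite{Kr} proved that $\tau^\phi$ is a retract when all unmarked zeros of $\phi$ have even order. Gekhtman and Markovic proposed that there are no other examples.

\begin{Conjecture}[\cite{GM}]\label{Conj}
If $\phi$ has an unmarked zero of odd order, then $\tau^\phi$ is not a holomorphic retract.
\end{Conjecture}

Our results involve four families of cyclic covers. In the table, $P_k$ is a polynomial of degree $k$, and the right-hand side of each equation has simple roots.
$$
\begin{array}{c|c|c|c|c}
 &\text{curve}&\phi&\text{stratum}&\text{genus}\\ \hline
\text{(A)}&y^3=P_3(x)&dx^2/P_3&\Q(1^3,-1^3)&1\\
\text{(B)}&y^3=P_4(x)&dx^2/P_4&\Q(4,1^4)&3\\
\text{(C)}&y^3=xP_5(x)&x\,dx^2/P_5&\Q(7,1^5)&4\\
\text{(D)}&y^5=P_3(x)&dx^2/P_3&\Q(3^4)&4
\end{array}
$$
A differential on a punctured surface is said to belong to one of these families if it does so after the punctures are filled in. Family (A) is a single $\GL_2^+(\R)$ orbit. Its orientation double cover is the {\em ornithorynque} of Forni and Matheus \cite{FM}, and we use the same name for (A).

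\begin{Theorem}[\bf Counterexample]\label{Counter}
Every differential in family {\rm(A)} generates a holomorphic retract. Hence Conjecture \ref{Conj} is false for $\T_{1,n}$ whenever $n\geq3$.
\end{Theorem}

\begin{Theorem}[\bf Main Result]\label{Main}
Let $g$ and $n$ be arbitrary. If $\phi$ has an unmarked zero of odd order and $\tau^\phi$ is a holomorphic retract of $\T_{g,n}$, then $\phi$ belongs to one of the families {\rm(A)--(D)}.
\end{Theorem}

Together with Kra's theorem, these give the following classification.

\begin{Corollary}
Suppose $g\neq3,4$. The Carath\'eodory and Teichm\"uller metrics agree on $\tau^\phi(\H)\subset\T_{g,n}$ if and only if either all unmarked zeros of $\phi$ have even order, or $g=1$ and $\phi$ belongs to family {\rm(A)}.
\end{Corollary}

We do not know whether (B), (C) and (D) generate retracts when one of their odd-order zeros is unmarked. These are the only cases of the classification that remain open.

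\subsection{Earlier work}
Markovic \cite{Mar} found the first Teichm\"uller disks which are not retracts. Conjecture \ref{Conj} was proved for $\T_{0,5}\cong\T_{1,2}$ in \cite{GM}, and for $\T_{0,6}\cong\T_{2,0}$ by Lin and Su \cite{LS}. Apisa and Wright \cite{AW} reduced it to two cases: entire components of strata, and loci of covers of genus zero strata. They also constructed infinitely many loci of covers which the cylinder deformations of \cite{GM} cannot rule out. Families (A)--(D) are among them.

The closest work is that of Apisa, Aygun, Novikov and Zimmer \cite{AANZ}. They proved the conjecture for $\T_{0,n}$, and for $\T_{1,n}$ apart from the ornithorynque, which they left undecided. They also proved it for almost every differential in each component of a stratum, with five possible exceptional components (up to regular punctures). Our theorems decide the ornithorynque, remove the five exceptions, and reduce the loci of covers in all genera to the list above.

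\subsection{Outline}
Section \ref{ORNI} proves Theorem \ref{Counter} and is independent of the rest of the paper. The retraction factors through a Deligne--Mostow period map to the ball in $\C^3$.

In Section \ref{CRIT}, we study the Hessian of a retraction $F$ in period coordinates. Its imaginary part is positive semidefinite. If $\phi$ is moved in a null direction, then $F$ remains a retraction onto the new disk. In Section \ref{DYN}, we show that positive Lyapunov exponents produce null directions. Thus all exponents normal to the locus of retracts vanish.

In Section \ref{STRATA}, we rule out entire components of strata. The null space is determined by $F$, and we contradict this by finding loops along which it has monodromy. In Section \ref{COVERS}, we treat loci of covers. The Eskin--Kontsevich--Zorich formula turns the vanishing of exponents into a condition on the ramification, which leads to (A)--(D).

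\section{The ornithorynque}\label{ORNI}
In this section, we construct a holomorphic map from $\T_{1,3}$ to the ball which is isometric on the disk of family (A).

\subsection{A map to the ball}
A point of $\T_{1,3}$ is a marked torus with punctures $q_1,q_2,q_3$. Let $u$ be a degree two function on the torus with poles at $q_1,q_2$ and with $u(q_3)=0$. It is unique up to scale, and we choose it to vary holomorphically over $\T_{1,3}$. Its critical values $u_1,\dots,u_4$ are finite and distinct. Define
$$
I=\int_\C|u|^{-1/3}\prod_{j=1}^4|u-u_j|^{-2/3}\,dA(u).
$$
This is a positive continuous function on $\T_{1,3}$, including at the points where some $u_j$ vanishes.

\begin{Lemma}\label{ball}
There are holomorphic functions $Z_0,\dots,Z_3$ on $\T_{1,3}$ with
$$I=|Z_0|^2-|Z_1|^2-|Z_2|^2-|Z_3|^2.$$
\end{Lemma}
{\em Proof:} Where all $u_j\neq0$, consider the multivalued form
$$\eta=u^{-1/6}\prod_j(u-u_j)^{-1/3}\,du.$$
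Its weights at $0,u_1,\dots,u_4,\infty$ are $\frac16,\frac13,\frac13,\frac13,\frac13,\frac12$. They lie in $(0,1)$ and sum to $2$. By Deligne and Mostow \cite[\S\S2--3]{DM}, the periods of $\eta$ form a local system of rank four, and $I=\int|\eta|^2$ is a flat Hermitian form of signature $(1,3)$ in these periods. This gives the $Z_k$ as multivalued functions.

Near $u_j=0$, a basis of periods consists of three integrals between the other four singular points, together with $\int_0^{u_j}\eta$. The first three are holomorphic in $u_j$. The last is $u_j^{1/2}$ times a holomorphic function, since $1-\frac16-\frac13=\frac12$.

Now $u_j$ vanishes exactly when $q_3$ is the corresponding critical point $c_j$ of $u$, and there $u_j$ is a unit times $(q_3-c_j)^2$. So all four periods extend holomorphically across $\{u_j=0\}\subset\T_{1,3}$. As $\T_{1,3}$ is simply connected, the $Z_k$ are single-valued. The identity extends by continuity. \qed

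This construction is closely related to the complex hyperbolic structures which Couwenberg, Heckman and Looijenga \cite{CHL} attach to the root system $D_4$. What we need is its restriction to the ornithorynque.

\subsection{Restriction to the disk}
For $\lambda\in\H$, let $P(x)=x^3+ax+b$ be defined by $(\wp')^2=4P(\wp)$, where $\wp$ is the Weierstrass function of $\Z+\lambda\Z$. Then
$$\int_\C|P|^{-1}dA=2\Im\lambda.$$
Up to marking and parametrization, the disk $\tau$ of family (A) sends $\lambda$ to the curve $y^3=P(x)$, punctured at its three points at infinity.

\begin{Lemma}\label{Fubini}
There is a nowhere vanishing holomorphic function $h$ with $I(\tau(\lambda))=|h(\lambda)|^2\Im\lambda$.
\end{Lemma}
{\em Proof:} We evaluate
$$J=\int_{\C^2}|y^3-P(x)|^{-5/3}\,dA(x)\,dA(y)$$
in two ways. The constants $c_1=\int|t^3-1|^{-5/3}dA$ and $c_2=\int|t(t-1)|^{-5/3}dA$ are finite. Integrating first in $y$ and rescaling gives
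$$J=c_1\int|P|^{-1}dA=2c_1\Im\lambda.$$
Next put $u=y-x$. Then
$$y^3-P(x)=3ux^2+(3u^2-a)x+(u^3-b),$$
a quadratic in $x$ with discriminant $\Delta(u)=-3u^4-6au^2+12bu+a^2$. Integrating first in $x$ and rescaling gives
$$J=c_2\int|3u|^{-1/3}|\Delta(u)|^{-2/3}\,dA(u).$$
On the curve, $y-x$ vanishes at the puncture where $y/x\to1$ and has simple poles at the other two punctures. Its critical values are the roots of $\Delta$. So the last integral is a constant times $I$, computed with this choice of scale for $u$. Replacing $u$ by $cu$ multiplies $I$ by $|c|^{-1}$, and the lemma follows. \qed

{\em Proof of Theorem \ref{Counter}:} By Lemma \ref{ball}, $\Phi=(Z_1,Z_2,Z_3)/Z_0$ maps $\T_{1,3}$ to the unit ball. Parametrize $\tau$ by the unit disk, and put $\varphi=\Phi\circ\tau$. After applying an element of $U(1,3)$ to the $Z_k$, we may assume $\varphi(0)=0$. By Lemma \ref{Fubini},
$$\log(1-\|\varphi(t)\|^2)-\log(1-|t|^2)$$
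is harmonic. Taking the Laplacian at $0$ gives $\|\varphi'(0)\|=1$. Let $F$ be the Hermitian inner product of $\Phi$ with $\varphi'(0)$. Then $F$ maps $\T_{1,3}$ to the unit disk, $F\circ\tau(0)=0$, and $(F\circ\tau)'(0)=1$. By the Schwarz lemma, $F\circ\tau=\id$.

For $n>3$, compose $F$ with the forgetful map $\T_{1,n}\to\T_{1,3}$. Finally, $dx^2/P$ has simple zeros at the three points where $y=0$, and these need not be punctures. \qed

\section{The Hessian of a retraction}\label{CRIT}
In this section, we give a criterion for a retraction onto one disk to be a retraction onto nearby disks. From now on, $\phi$ is not the square of an Abelian differential.

\subsection{Period coordinates}
Let $\pi:\tQ\to\T$ be the bundle of nonzero integrable quadratic differentials, and let $\Q$ be its quotient by the mapping class group. A stratum records the orders of the singularities and which of them are punctures.

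Given $\phi$ on $X$, let $(\hat X,\omega)$ be the closed orientation double cover. Let $\hat\Sigma$ be the preimage of the zeros and punctures. Write
$$p:H^1_-(\hat X,\hat\Sigma;\R)\to H:=H^1_-(\hat X;\R)$$
for the projection between anti-invariant cohomology groups. The relative class $\omega=\bx+i\by$ is a local coordinate on the stratum. We use the symplectic form $\langle v,w\rangle=\frac12\int_{\hat X}v\wedge w$ on $H$, extended complex bilinearly and pulled back by $p$. Let $E\subset H$ be the symplectic complement of $\bx$ and $\by$.

If a relative class $w$ is represented by a form vanishing near $\hat\Sigma$, then $\pi_*w$ is the Beltrami differential $w^{0,1}/\omega$. We identify a quadratic differential $\psi$ with the covector
$$\psi(\pi_*w)=\frac12\int_{\hat X}\frac{\psi}{\omega}\wedge w.$$
This is $-2i$ times the usual pairing. The Schwarz--Pick lemma for a holomorphic $F:\T\to\H$ then reads
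\begin{equation}\label{SP}
\|dF_X\|_{L^1}\leq\Im F(X).
\end{equation}

Suppose $\phi$ has unit area and $F\circ\tau^\phi=\id_\H$. Let $\phi_\lambda$ be the differential with periods $\omega_\lambda=\bx+\lambda\by$, so that $\tau^\phi(\lambda)=\pi(\phi_\lambda)$. The equation $dF(\pi_*\by)=1$ says $\int(dF/\phi_\lambda)|\phi_\lambda|=\Im\lambda$. By \eqref{SP}, this forces $dF=\phi_\lambda$ at $\tau^\phi(\lambda)$, as in \cite{Mar,GM}. So for small $\xi\in p^{-1}(E)\otimes\C$,
$$f(\lambda,\xi):=F(\pi(\omega_\lambda+\xi))=\lambda+\tfrac12A_\lambda(\xi,\xi)+O(|\xi|^3),$$
where $A_\lambda$ is a symmetric bilinear form depending holomorphically on $\lambda$.

\subsection{The null space}
\begin{Lemma}\label{formula}
For each $\lambda$ and $v$, there is a holomorphic anti-invariant $1$-form $h_v$ on the double cover of $\phi_\lambda$ such that
$$A_\lambda(v,w)=\langle v+h_v,w\rangle\quad\text{for all }w\in p^{-1}(E).$$
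In particular, $A_\lambda$ descends to $E$.
\end{Lemma}
{\em Proof:} The holomorphic section $\Psi(\phi')=dF_{\pi(\phi')}-\phi'$ vanishes at $\phi_\lambda$. Let $\eta_v$ be its derivative there in the direction $v$, and put $h_v=\eta_v/\omega_\lambda$. We have
$$\partial_wf(\lambda,\xi)=\langle\xi,w\rangle+\Psi(\pi_*w).$$
Differentiating in $\xi$ gives the formula, provided the meromorphic form $h_v$ has no poles.

For small real $t$, let $\phi^t$ have periods $\omega^t=\omega_\lambda+tv$, and put $\rho_t=dF/\phi^t$. By \eqref{SP},
$$0\leq\int(|\rho_t|-\Re\rho_t)|\phi^t|\leq\Im F-\Re\left(\tfrac i2\,dF(\pi_*\overline{\omega^t})\right).$$
The right side is real-analytic in $t$, nonnegative, and zero at $t=0$. So it is $O(t^2)$. Away from the singularities, $\rho_t=1+t\eta_v/\phi_\lambda+O(t^2)$. Fatou's lemma gives
$$\int\big(\Im(\eta_v/\phi_\lambda)\big)^2|\phi_\lambda|<\infty.$$
The same holds for $iv$. Thus $h_v$ is square-integrable, and hence holomorphic. \qed

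\begin{Theorem}\label{null}
The form $\Im A_\lambda$ is positive semidefinite on $E$. Its null space $K$ is isotropic and independent of $\lambda$. If $\xi\in p^{-1}(K)\otimes\C$ is small and $\phi'$ has periods $\omega+\xi$, then $F\circ\tau^{\phi'}=\id_\H$, and the null space at $\phi'$ contains $K$.
\end{Theorem}
{\em Proof:} Let $v\in p^{-1}(E)$ be real, and suppose
$$f(\lambda,\zeta v)=\lambda+a(\lambda)\zeta^k+O(\zeta^{k+1}),\qquad k\geq2.$$
Fix $\alpha,\beta\in\R$. For small $t>0$, the restriction of $F$ to the disk of $\omega+t(\alpha+i\beta)v$ is a self-map of $\H$ of the form
$$f(\lambda,t(\alpha+\beta\lambda)v)=\lambda+t^kG(\lambda)+O(t^{k+1}),\qquad G=a(\lambda)(\alpha+\beta\lambda)^k.$$
The Schwarz--Pick lemma gives $\Im G-\Im\lambda\,\Re G'\geq0$. Fix $\lambda$, and let $\zeta=\alpha+\beta\lambda$ run over the unit circle. Since $\beta\Im\lambda=\Im\zeta$, the inequality becomes
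\begin{equation}\label{trig}
\tfrac k2\Im(a\zeta^{k-2})+(1-\tfrac k2)\Im(a\zeta^k)-\Im\lambda\,\Re(a'\zeta^k)\geq0.
\end{equation}
If $k=2$, averaging over the circle gives $\Im a\geq0$. So $\Im A_\lambda$ is semidefinite, and its null space is constant by the maximum principle. If $k\geq3$, the left side of \eqref{trig} has mean zero and so vanishes identically. This forces $a=0$. Therefore, if $A_\lambda(v,v)=0$ for all $\lambda$, then $f(\lambda,\zeta v)\equiv\lambda$.

Now let $v\in K$. By Lemma \ref{formula}, $\langle h_v,w\rangle$ is real for all $w\in E$. So the projection of $h_v$ to $E\otimes\C$ is both real and of type $(1,0)$, and it vanishes. Thus
\begin{equation}\label{Kformula}
A_\lambda(v,w)=\langle v,w\rangle\qquad(v\in K,\ w\in E).
\end{equation}
On $K\times K$, the left side is symmetric and the right side is antisymmetric, so both vanish. Hence $K$ is isotropic and $f(\lambda,\xi)=\lambda$ for $\xi\in p^{-1}(K)$. By holomorphy the same holds on the complexification. The last assertions follow, since $F\circ\tau^{\phi'}(\lambda)=f(\lambda,\Re\xi+\lambda\Im\xi)$. \qed

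\subsection{Leaves}
A matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\R)$ replaces $\omega_\lambda$ by $(c\lambda+a)\omega_{m(\lambda)}$, where $m(\lambda)=\frac{d\lambda+b}{c\lambda+a}$. Since $m'=(c\lambda+a)^{-2}$, the new retraction $m^{-1}\circ F$ has Hessian
\begin{equation}\label{cov}
A'_\lambda=A_{m(\lambda)}.
\end{equation}
Say that $F$ is {\em extremal} at $\phi$ if $F\circ\tau^\phi$ is an automorphism of $\H$. After normalizing, we obtain a null space $K(\phi,F)$, and by \eqref{cov} it is constant along $\GL_2^+(\R)$ orbits. Say that $F$ is {\em Lagrangian} at $\phi$ if moreover $K(\phi,F)$ is Lagrangian in $E$. This is a closed condition on pairs $(\phi,F)$, with $\phi$ in a fixed stratum.

\begin{Corollary}\label{leaf}
Suppose $F$ is Lagrangian at $\phi$, with null space $K$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item Take a path from $\phi$ in its stratum of $\tQ$, and transport $K$ along it. If $\langle\omega,K\rangle=0$ throughout, then $F$ is Lagrangian with null space $K$ at every point of the path.
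\item Near $\phi$, a differential $\phi'$ in the stratum is proportional to $dF$ if and only if $\langle\omega',K\rangle=0$.
\end{enumerate}
\end{Corollary}
{\em Proof:} We have $K^\perp=\R\bx\oplus\R\by\oplus K$. So the $\GL_2^+(\R)$ orbits of the differentials in Theorem \ref{null} fill a neighborhood of $\phi$ in the {\em leaf} $\{\langle\omega',K\rangle=0\}$. The conclusion of (a) thus holds on an open and closed subset of the path.

For (b), the locus in question is $\C^*\cdot\{\Psi=0\}$, and it contains the leaf. A vector $\alpha\omega+\beta\by+v$ lies in the kernel of $d\Psi$ exactly when $h_v=2\alpha\omega$. In that case $A_i(v,\cdot)=\langle v,\cdot\rangle$. The vectors of $E\otimes\C$ with this property form an isotropic subspace, which contains $K$ by \eqref{Kformula} and so equals $K\otimes\C$. Hence the Zariski tangent space of the locus has dimension at most $2+\dim p^{-1}(K)$. This is the dimension of the leaf. \qed

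\section{Dynamics on moduli space}\label{DYN}
In this section, we use the Kontsevich--Zorich cocycle to produce null vectors. Let $\cR\subset\Q$ be the set of differentials which generate retracts. It is closed and $\GL_2^+(\R)$-invariant \cite[\S2.3]{GM}. By \cite{EMM}, its intersection with a stratum is a finite union of affine invariant submanifolds. We call the maximal ones the {\em components} of $\cR$.

\begin{Lemma}\label{exponents}
Let $\M\subset\cR$ be an affine invariant submanifold. Let $W\subset E$ be a continuous $\SL_2(\R)$-invariant subbundle over $\M$ with $j$ positive Lyapunov exponents. Then every $\psi\in\M$ has a retraction $F$ with $\dim(K(\psi,F)\cap W)\geq j$.
\end{Lemma}
{\em Proof:} Choose $\phi\in\M$ so that almost all of its rotations are Oseledets generic and have dense forward orbit in the unit area locus. Fix a retraction for $\phi$. The trace of $\Im A_\lambda$ in a fixed basis is a nonnegative harmonic function on $\H$. By Fatou's theorem, it is bounded along almost every geodesic ray from $i$. Choose such a ray which is also generic in the above sense.

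Along this ray, the Hodge norm tends to infinity uniformly on the unit sphere of some $j$-dimensional subspace $U\subset W$. Pick times at which the ray approaches $\psi$ in moduli space. Apply mapping classes, normalize the retractions, and pass to a subsequence. The retractions converge by Montel's theorem, and the subspaces $U$ converge to a $j$-dimensional subspace of $W_\psi$. By \eqref{cov}, the limiting form $\Im A$ vanishes on this subspace. \qed

For a component $\M$ of $\cR$, let $T\M$ denote the real form of its tangent space. The space $p(T\M)$ is symplectic \cite{AEM}. Let $V\subset E$ be its symplectic complement in $H$.

\begin{Proposition}\label{structure}
We have $T\M=p^{-1}(V^\perp)$, and all Lyapunov exponents of $V$ are zero.
\end{Proposition}
{\em Proof:} Take a smooth point $\psi\in\M$ lying on no other component. By Theorem \ref{null}, every retraction for $\psi$ satisfies $p^{-1}(K)\subset T\M$. Thus $\ker p\subset T\M$ and $K\cap V=0$. By Lemma \ref{exponents}, $V$ has no positive exponent. It is symplectic, so it has no negative exponent either. \qed

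In particular, $V=0$ exactly when $\M$ is a component of a stratum. In that case we need some control of the null space. The {\em class} of a cylinder is the element of $H$ dual to the anti-invariant lift of its core curve.

\begin{Lemma}\label{cylinders}
Suppose $\cR$ contains a component $\cC$ of a stratum. Let $\phi\in\cC$, and let $L\subset H$ be spanned by the classes of some horizontal cylinders of $\phi$. Then some $F$ is Lagrangian at $\phi$ with $K(\phi,F)\supset L\cap E$.
\end{Lemma}
{\em Proof:} By Trevi\~no \cite{Tr}, all exponents of $H$ over $\cC$ are nonzero. So by Lemma \ref{exponents}, every point of $\cC$ has a Lagrangian retraction. We can approximate $\phi$ by square-tiled surfaces on which the given cylinders stay horizontal. By Montel's theorem, we may therefore assume $\phi$ is square-tiled.

Some horizontal shear of $\phi$ is then an affine multi-twist. It acts on $H$ by $1+N$, where $N^2=0$ and
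$$\langle Nv,v\rangle=\pm\sum_j n_j\langle v,c_j\rangle^2.$$
Here $n_j>0$, and the $c_j$ are the classes of all the horizontal cylinders. The set of Lagrangian null spaces at $\phi$ is compact and invariant under $1+N$. So for any member $K_0$, it contains the $N$-invariant space $K=\lim_{k\to\infty}(1+kN)K_0$. For $v\in K$ we get $\langle Nv,v\rangle=0$, so $K\perp L$. As $K$ is Lagrangian in $E$, it contains $L\cap E$. \qed

\section{Components of strata}\label{STRATA}
In this section, we prove the following.

\begin{Theorem}\label{strata}
A component $\cC$ of a stratum with an unmarked odd-order zero $z$ is not contained in $\cR$.
\end{Theorem}

Say that $z$ {\em can be merged} if $\cC$ degenerates to a differential on a smooth closed surface in which $z$ has collided with one other singularity $z'$ of odd order, possibly a pole, and no other points have collided. We check in the Appendix that $z$ can be merged unless, ignoring regular punctures, $\cC$ is one of
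\begin{equation}\label{four}
\Q(5,-1),\quad\Q(4,1,-1),\quad\Q^{\rm irr}(9,-1),\quad\Q^{\rm irr}(6,3,-1).
\end{equation}
So Theorem \ref{strata} follows from Propositions \ref{merge} and \ref{pants} below.

\subsection{Collisions}
The next proposition is essentially due to \cite{AANZ}, who build on \cite{Mar}. We give a short proof using the null space.

\begin{Proposition}\label{merge}
If $z$ can be merged, then $\cC\not\subset\cR$.
\end{Proposition}
{\em Proof:} Close to the merged differential, $z$ and $z'$ are joined by a saddle connection $\delta$ much shorter than all others, and there is a cylinder $C_0$ disjoint from $\delta$. Saddle connections which stay parallel under all small deformations have length ratio at most two \cite{MZ}. So no other saddle connection stays parallel to $\delta$. After a perturbation and a linear map, $\delta$ is vertical and $C_0$ is horizontal. Subject to these conditions, make the imaginary parts of the periods rational and the real parts generic. The resulting $\phi$ is Jenkins--Strebel, and $\delta$ is its only vertical saddle connection. In particular, its vertical foliation is minimal.

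Multiply by $t$ the heights of the horizontal cylinders which meet $\delta$, obtaining $\phi^t$. Vertical leaves reach $C_0$ in bounded time, so $\delta$ is the only saddle connection contracted as $t\to0$. Since $z$ is unmarked, $\phi^t$ converges in $\tQ$ to a differential $\phi^0$ in which $z$ and $z'$ have merged. Near $\phi^0$, a short arc from $z$ to $z'$ lifts to a closed curve on $\hat X$. Its class, also called $\delta\in H$, is parallel up to sign.

Suppose $\cC\subset\cR$. Apply Lemma \ref{cylinders} to all the horizontal cylinders of $\phi$. Then $L\subset\R\by+K$, so by Corollary \ref{leaf}(a), $F$ is Lagrangian at every $\phi^t$ with null space $K$. Some combination of the classes of $C_0$ and of a cylinder crossing $\delta$ lies in $L\cap E$, and $\delta$ has nonzero period. Hence
\begin{equation}\label{delta}
\langle K,\delta\rangle\neq0,\qquad\delta\notin K.
\end{equation}

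Consider the differentials in the closure of the stratum which are proportional to $dF$. They form an analytic set. Let $Z$ be a local irreducible component at $\phi^0$ containing some $\phi^t$, and let $Z^\circ$ be its intersection with the stratum. Then $Z^\circ$ is connected. By Corollary \ref{leaf}, the subset where $F$ is Lagrangian is open and closed in $Z^\circ$, and the null space is parallel on it. So \eqref{delta} holds throughout $Z^\circ$.

Choose a holomorphic disk in $Z$ centered at $\phi^0$ and otherwise contained in $Z^\circ$. Along its boundary, $z$ winds a nonzero number of times around $z'$. The monodromy on $H$ is therefore $v\mapsto v+c\langle v,\delta\rangle\delta$ with $c\neq0$. It must preserve $K$, which contradicts \eqref{delta}. \qed

\subsection{Moving a zero in a pair of pants}
For the components \eqref{four}, we use a different loop. Let $\psi$ be a half-translation surface with three cone points of angles $e_0\pi,e_1\pi,e_\infty\pi$, and let
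$$\chi=e^{2s}\,\frac{(x-z)^m(x-w)^{m'}}{x^{e_0+2}(x-1)^{e_1+2}}\,dx^2,\qquad m+m'=e_0+e_1+e_\infty+2.$$
We use the following data:
$$
\begin{array}{c|c|c}
\psi&(e_0,e_1,e_\infty)&(m,m')\\ \hline
\Q(-1^4)&(1,1,1)&(5,0)\text{ or }(1,4)\\
\Q(1,1,-1,-1)&(1,3,3)&(9,0)\text{ or }(3,6).
\end{array}
$$
The poles of $\chi$ have odd order. So its three ends are isometric to exteriors of balls in cones of angles $e_j\pi$. When $\Re s$ is very negative, we can remove small balls about the three cone points of $\psi$ and glue in $\chi$ with its ends truncated. There are finitely many ways to match the horizontal directions. This is the simplest case of the plumbing in \cite{BCGGM}.

\begin{Lemma}\label{glue}
Each component in \eqref{four} contains a surface obtained in this way.
\end{Lemma}
{\em Proof:} The first two strata are connected. In the last two, write the divisor of the differential as $3D-q$. The irregular component is characterized by $h^0(D)=2$ \cite{CM}. Fix $z,w\neq0,1$, possibly equal. For small $\varepsilon\neq0$, consider the smooth plane quartic
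$$G_\varepsilon:=y\big((x+1)y^2-x(x-1)\big)+\varepsilon(x-z)(x-w)^2=0.$$
It meets the line at infinity in a divisor $3o+q$. The function $y$ has divisor $D-2o-q$, where $D=(z,0)+2(w,0)$. So $\phi_\varepsilon=y^3(dx/\partial_yG_\varepsilon)^2$ has divisor $3D-q$ and lies in the irregular component.

As $\varepsilon\to0$, the quartic degenerates to a smooth cubic together with the line $y=0$. On the cubic, $\phi_\varepsilon$ converges to $y$ times the square of a holomorphic $1$-form. This limit lies in $\Q(1,1,-1,-1)$, and the line passes through its two zeros and one of its poles. Small loops about these three points cut off a pair of pants containing $D$. The flat holonomy of $\phi_\varepsilon$ along each loop is a half-turn, so the loop can be replaced by a round circle about the fixed point of the half-turn. Cutting along the three circles and completing both sides with pieces of cones exhibits $\phi_\varepsilon$ as a glued surface. \qed

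\begin{Proposition}\label{pants}
If $\cC$ is one of the components \eqref{four}, then $\cC\not\subset\cR$.
\end{Proposition}
{\em Proof:} Starting from Lemma \ref{glue}, we may shrink $\chi$ and then vary $\psi,z,w$ without leaving $\cC$. Fix $\psi$ so that the classes of its horizontal cylinders span a Lagrangian. In the connected stratum $\Q(1,1,-1,-1)$, a double cover of an L-shaped pillowcase branched over four poles will do. Place any regular punctures on $\psi$.

Fix $w$, and let $\widetilde P$ be the universal cover of $P=\C\setminus\{0,1,w\}$. (Omit $w$ if $m'=0$.) Gluing gives a family $\phi(s,z)\in\tQ$, defined for $z\in\widetilde P$ and $\Re s$ sufficiently negative, locally uniformly in $z$. Each gluing circle has connected preimage in $\hat X$. So there is a symplectic splitting
$$H=H_\psi\oplus H_\chi,\qquad\omega=\omega_\psi+e^s\varpi(z).$$
Here $H_\chi$ is the cohomology of the Legendre curve $y^2=x(x-1)(x-z)$, and $\varpi:\widetilde P\to H_\chi\otimes\C$ is the class of $e^{-s}\sqrt\chi$. The map $\varpi$ is holomorphic and equivariant, and $\pi_1P$ acts on $H_\chi$ through a lattice. We need two facts.

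{\bf (i)} {\em There is a subgroup $\Delta\subset\pi_1P$, fixing no line in $H_\chi$, with $\phi(s,kz)=\phi(s,z)$ for all $k\in\Delta$.}

A normal subgroup $\Gamma$ of finite index preserves the choices made in the gluing, including the branches of $\sqrt\chi$ at the ends. An element of $\Gamma$ changes only the marking. The points $0,1,\infty,w$ do not move and $z$ is not a puncture, so the change is a product of twists about the three gluing circles. These twists commute, so we take $\Delta=[\Gamma,\Gamma]$. Its image is an infinite normal subgroup of a lattice and so fixes no line.

{\bf (ii)} {\em For suitable $w$, every real line in $H_\chi$ is a value of $[\varpi]:\widetilde P\to\C\mathbb P^1$ at a point where $\varpi\neq0$ and $[\varpi]$ is locally injective.}

First set $w=0$, and let $\nu=(m+m'-1)/2\in\{2,4\}$. Up to nonzero constants, as $z\to0$ the periods around $[0,z]$ and $[z,1]$ are asymptotic to
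$$z^\nu B\left(\tfrac m2+1,\tfrac{m'-1}2\right)\quad\text{and}\quad B\left(\nu,-\tfrac{e_1}2\right).$$
Both beta values are finite and nonzero. So the imaginary part of the ratio of these periods changes sign, and this persists for small $w\neq0$. The set of values described in (ii) is therefore open, invariant under a lattice, and meets $\R\mathbb P^1$. Hence it contains $\R\mathbb P^1$.

Now let $v\in H_\chi$ be nonzero, and put $\ell(z)=\langle\varpi(z),v\rangle$. Choose $k\in\Delta$ with $k^{-1}v$ not parallel to $v$. By (ii), there is $z_1$ with $[\varpi(z_1)]=[k^{-1}v-v]$. Then
$$\ell(kz_1)=\ell(z_1)\neq0.$$
Also by (ii), $\ell$ has a simple zero. So each nonzero level set of $e^s\ell(z)$ in $\C\times\widetilde P$ is connected. Fix $z_0$ with $[\varpi(z_0)]$ not real. Then, for some $s_1$, there are paths in one level set joining $(s_0,z_0)$ to both $(s_1,z_1)$ and $(s_1,kz_1)$.

These paths can be deformed continuously under small changes of $v$, and they are translated by changes of $s_0$. Since $\R\mathbb P^1$ is compact, we can fix $s_0$ so that, for every $v$, such paths exist within the domain of the family $\phi(s,z)$.

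Suppose $\cC\subset\cR$. Apply Lemma \ref{cylinders} at $\phi(s_0,z_0)$ to the horizontal cylinders of $\psi$. The space $K_1=L\cap E$ is a maximal isotropic subspace of $E\cap H_\psi$, and it has codimension one in $K$. So
$$K=K_1\oplus\R(u+v),\qquad u\in H_\psi,\quad0\neq v\in H_\chi.$$
Along the paths chosen for this $v$, we have $\langle\omega,K\rangle=0$. By Corollary \ref{leaf}(a), the null space is $K$ at both endpoints. By (i), the endpoints are the same point of $\tQ$, and the two copies of $H$ are identified by $\id\oplus k$. So $\id\oplus k$ preserves $K$. This is impossible, since $k$ does not fix the line through $v$. \qed

\section{Covers of the sphere}\label{COVERS}
In this section, $\M$ is a component of $\cR$ with an odd-order zero and with $V\neq0$. We show that $\M$ is one of (A)--(D), and then prove the main theorem.

\subsection{The structure of the cover}
We use two known results.
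\begin{itemize}
\item Any one cylinder of a surface in $\cR$ can be sheared and stretched without leaving $\cR$ (\cite[Corollary 4.4]{GM}; see \cite[\S1.5]{AW}).
\item A proper invariant subvariety of a component of a stratum with this property is a full locus of covers of a genus zero stratum (\cite[Theorem 1.1 and Corollary 1.3]{AW}; see also \cite[\S2]{AANZ}).
\end{itemize}
By the first, the class of every cylinder lies in $V^\perp$.

Forget the punctures at regular points, which move freely by Proposition \ref{structure}. Then $\M$ consists of covers $f:X\to Y$ of some degree $d\geq2$, where $Y$ runs over a genus zero stratum $\N$. The marked points of $Y$ are the regular points lying under zeros of $X$. We have $T\M=f^*T\N$. There are two cases.

{\bf (Case 1)} $Y$ has a zero.

{\bf (Case 2)} $Y$ is a pillowcase, possibly with marked points. The absolute periods of $\omega$ then form a lattice $\Lambda$. We take $Y$ to be $(\C/\Lambda)/\pm1$, with $f$ given by integrating $\omega$ from an odd-order zero. Thus the lift $\hat f:\hat X\to\hat Y=\C/\Lambda$ is surjective on integral first homology.

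Since $\ker p\subset f^*T\N$, the even-order zeros of $X$ map injectively to the even-order zeros and marked points of $Y$. This has three consequences.
\begin{itemize}
\item An even-order zero or marked point of $Y$ has exactly one singular preimage.
\item Over an odd-order zero, all ramification indices are odd.
\item Over a pole, every ramification index is odd or equal to $2$.
\end{itemize}
Call a pole {\em hidden} if all its indices equal $2$.

A simple closed curve on $Y$ enclosing singularities of total order $-2$ becomes the core of a cylinder when it is pinched. Call a curve {\em admissible} if it encloses two poles and no zeros, and, in Case 1, no marked points.

\begin{Lemma}\label{good}
The degree $d$ is odd, and the monodromy of every admissible curve is a $d$-cycle.
\end{Lemma}
{\em Proof:} We first show that an admissible curve $\gamma$ either has connected preimage or {\em splits} into two curves of degree $d/2$.

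In Case 1, realize $\gamma$ as the core of a cylinder $C$ whose far boundary contains a zero of $Y$. Generically $C$ is not dense, so we may keep the marked points outside its closure. Every lift of the far boundary contains a zero. So a cylinder of $X$ meeting $f^{-1}(C)$ consists of one or two lifts of $C$, and its height is once or twice that of $C$ on all nearby surfaces in $\M$. Cylinders can be stretched independently, so there is only one such cylinder. If it consists of two lifts, then $\gamma$ splits and both enclosed poles are hidden.

In Case 2, let $\gamma_1$ be a lift of $\gamma$ of degree $k$, and let $c\in H_1(\hat Y;\Z)$ be the primitive class determined by $\gamma$. The class of $\gamma_1$ lies in $V^\perp$, so its anti-invariant lift is $2k/d$ times the transfer of $c$. The transfer is primitive because $\hat f_*$ is surjective. Hence $d\mid 2k$. If $\gamma_1$ separates $X$, its anti-invariant lift is divisible by two, and so $k=d$. If $\gamma$ splits, the two lifts have the same class in $H$, so some component of their complement has trivial linear holonomy. This component has at least two boundary curves, so it is the whole preimage of one side of $\gamma$. The two poles on that side are hidden.

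It remains to rule out even $d$, for which a $d$-cycle is an odd permutation. Among any three poles, two have monodromies of the same sign, and an admissible curve around these two splits. So there are two hidden poles. In Case 1, the same argument shows that at most one pole is not hidden.

Suppose $d>2$, so that no admissible curve has a fixed sheet. Let $Y_1$ be a disk containing just two hidden poles, with monodromies $a,b$, and let $Y_2$ be its complement. Each orbit of $\langle a,b\rangle$ consists of two cycles of $ab$. So $\langle a,b\rangle$ is transitive and $ab$ has two cycles $O_1,O_2$. Any point of $O_1$ is exchanged with any point of $O_2$ by some $r=(ab)^ja$, and each such $r$ is the monodromy of a simple loop about one pole in $Y_1$.

Let $\sigma$ be the monodromy of a simple loop in $Y_2$ enclosing one pole and, in Case 2, any set of marked points. Each $r\sigma$ is the monodromy of an admissible curve, so it has no fixed point. Therefore $\sigma$ preserves $O_1$. In Case 1, $Y$ has at least five poles, so $Y_2$ contains two more hidden poles. Their monodromies generate a transitive group, a contradiction. In Case 2, these loops generate the fundamental group of the punctured disk $Y_2$. So $f^{-1}(Y_2)$ is disconnected and the lifts of $\partial Y_1$ separate $X$. This is again a contradiction.

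Suppose $d=2$. Since $X$ has an odd-order zero, we are in Case 1. The cover $\hat X\to Y$ has group $(\Z/2)^2$. Its third intermediate double cover $Y'$ is branched over the set $B$ of singular and marked points other than the hidden poles, and $V=H^1(Y')$. So $|B|\geq4$. Enclose two points of $B$ together with enough hidden poles to make the total order $-2$. This curve is the core of a cylinder and lifts to a nonseparating curve on $Y'$. So there is a cylinder of $X$ whose class is not in $V^\perp$, a contradiction. \qed

It follows that all poles have monodromies of the same sign. In Case 2, it also follows that the ramification index over each marked point is odd. Finally,
\begin{equation}\label{fixed}
\text{at most one pole has an unramified preimage.}
\end{equation}
Indeed, suppose the monodromies $a$ and $\sigma$ of two poles both have fixed points. Let $b$ belong to a third pole. Conjugating $a$ by a power of the $d$-cycle $ab$ makes the fixed points coincide, and this gives an admissible curve with a fixed sheet.

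\subsection{The sum of the exponents}
For a cone point of angle $e\pi$, put $\kappa(e)=e+2/e$ if $e$ is odd and $\kappa(e)=e-4/e$ if $e$ is even. Let $\Lambda^-$ be the sum of the nonnegative exponents of $H$. The formula of Eskin, Kontsevich and Zorich \cite[Theorem 2]{EKZ}, which applies to every affine invariant submanifold by \cite{AMY}, states
$$24\Lambda^-=\sum\kappa(e)+8\pi^2c_{\rm area}.$$
Here $c_{\rm area}$ is the area Siegel--Veech constant. In genus zero, the same theorem gives $8\pi^2c_{\rm area}=\sum(4/e-e)$.

By Proposition \ref{structure}, $\Lambda^-(\M)=\Lambda^-(\N)$. The cover multiplies area by $d$ and circumferences by at most $d$, so $c_{\rm area}(\M)\geq c_{\rm area}(\N)/d$. In Case 2 this is an equality, by Lemma \ref{good}. For a singular or marked point $\mathsf y\in Y$ of angle $e\pi$, with ramification indices $k$, put
$$T_{\mathsf y}=\sum_k\kappa(ke)-\kappa(e)-\left(1-\tfrac1d\right)\left(\tfrac4e-e\right).$$
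We conclude that
\begin{equation}\label{sum}
\sum_{\mathsf y}T_{\mathsf y}\leq0,\quad\text{with equality in Case 2.}
\end{equation}
Our description of the ramification gives
\begin{align*}
T_{\mathsf y}&=\textstyle\sum_{k\text{ odd}}(k+2/k)-6+3/d&&\text{at a pole,}\\
T_{\mathsf y}&=2k-2/k&&\text{at a marked point with index }k\geq2,\\
T_{\mathsf y}&\geq(d-1/d)e-6(1-1/d)/e&&\text{at a zero.}
\end{align*}
Equality in the last line requires total ramification.

\begin{Proposition}\label{case1}
In Case 1, $\M$ is family {\rm(C)}.
\end{Proposition}
{\em Proof:} Group each zero of angle $e\pi$ with $e-2$ poles. Four poles are left over, and we include among them the exceptional pole of \eqref{fixed}, if there is one. That pole contributes at least $3/d-3$, and every other pole at least $3/d-7/3$. Each group therefore contributes at least $3d+2/d-13/3>0$, and
$$\sum T_{\mathsf y}\geq3d+14/d-43/3.$$
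This is positive for $d\geq5$, so $d=3$.

The monodromies at the poles have the same sign, so by \eqref{fixed} none is a transposition. Each pole thus contributes at least $-4/3$. Each group contributes at least $4e/3+8/3-4/e\geq16/3$. By \eqref{sum}, equality holds throughout. So $\N=\Q(1,-1^5)$, there are no marked points, and $f$ is totally ramified over all six points. The monodromy group is $\Z/3$. By Lemma \ref{good}, the five poles have equal monodromy, and then so does the zero. This is (C). \qed

\subsection{Pillowcase covers}
\begin{Proposition}\label{case2}
In Case 2, $\M$ is one of the families {\rm(A), (B), (D)}.
\end{Proposition}
{\em Proof:} Let $k$ run over the odd ramification indices above the four poles, and let $l\geq3$ run over the indices of the singular points above the marked points. Equation \eqref{sum} reads
\begin{equation}\label{dio}
\sum\left(k+\frac2k\right)+\sum\left(2l-\frac2l\right)+\frac{12}d=24.
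\end{equation}
Let $s_j$ be the sum of the odd indices above the $j$th pole, and let $S=s_1+\dots+s_4$. The monodromy at that pole has sign $(-1)^{(d-s_j)/2}$. So the $s_j$ are odd and congruent modulo $4$, and $4\mid S$. Divide \eqref{dio} by two and reduce modulo $4$, using that an odd number is its own inverse. This gives $S\equiv4\pmod8$. By \eqref{fixed}, $S\geq10$. So $S=12$ or $S=20$.

If $S=12$, then every $s_j=3$. If some pole has three unramified preimages, \eqref{dio} forces $d=3$ with no marked points. Otherwise all $k=3$, and \eqref{dio} forces $d=3$ with one marked point, of index $3$. In either case the cover is cyclic, and by Lemma \ref{good} the ramified poles have equal monodromy. These are (A) and (B).

If $S=20$, there are no marked points and $\sum1/k+6/d=2$. The tuple $(s_j)$ is one of $(5,5,5,5)$, $(1,5,5,9)$, $(3,3,7,7)$, $(3,3,3,11)$. The only lists of odd indices with $\sum1/k<2$ are
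$$(5;5;5;5),\quad(1;5;5;9),\quad(3;3;7;7),\quad(3;3;3;11),\quad(3;3;3;5,3,3).$$
The first gives $d=5$, the last gives $d=45$, and the others give no integer $d$.

To treat these two cases, fix a periodic direction and normalize the edges of the pillowcase to have length one. Then $X$ is a single cylinder $\R/2d\Z\times[0,1]$, with each boundary circle glued to itself. If a nonsingular boundary point $t$ is glued to $t'$, call $t'-t\in\R/2d\Z$ its {\em displacement}.

No displacement occurs on both circles. Otherwise, two parallel segments across the cylinder would join up to a closed geodesic crossing the core twice. But by Lemma \ref{good}, a closed geodesic which crosses the core does so at least $2d$ times.

{\em The case $d=5$.} Each circle consists of ten unit sides. The displacement at the midpoint of a side is odd. It is not $\pm1$, since $X$ has no poles. So it is always $5$ on one circle and always $\pm3$ on the other. All such pairings are invariant under translation by $2$, so the cover is cyclic. Its four monodromies are nonzero elements of $\Z/5$ with sum zero and nonzero pairwise sums. Up to order and scale they are $(1,1,1,2)$. This is (D).

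{\em The case $d=45$.} Three of the poles have just one singular preimage, a simple zero. Two of these zeros lie on opposite circles. Join them by a segment crossing the cylinder once, and pass to the direction of this segment. Now one circle has these two zeros as its only singularities. It is a hexagon with opposite sides glued, and one pair of sides has length $1$. The other two lengths are odd and sum to $44$, so one is at least $23$. The displacements on this circle therefore cover $(22,68)$.

So on the other circle, the displacement has a representative $D(t)\in[-22,22]$. This circle has vertices of valence $3,3,3,5$, and hence $14$ sides. The function $D$ has slope $-2$, so its jumps sum to $180$. Order the corners $t_j$ of a vertex so that the side starting at $t_j$ is glued to the side ending at $t_{j+1}$. The jumps at these corners sum to $2\sum_jD(t_j^+)$, and $\sum_jD(t_j^+)\in90\Z$. For a trivalent vertex this sum must be $0$. So for the $5$-valent vertex it is $90$, and all five terms are positive.

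The corners of that vertex thus cut the circle into five arcs $[t_j,t_{j+1}]$, in each of which the first side is glued to the last. As $X$ has no poles, each arc contains at least three sides. This gives at least $15$ sides, a contradiction. \qed

\subsection{Proof of the main theorem}
{\em Proof of Theorem \ref{Main}:} Suppose $\phi\in\cR$ has an unmarked zero of odd order, and let $\M$ be a component of $\cR$ containing it. By Theorem \ref{strata}, $\M$ is not a component of a stratum. So $V\neq0$ by Proposition \ref{structure}. Propositions \ref{case1} and \ref{case2} now show that $\phi$ belongs to one of (A)--(D). \qed

\section{Appendix: merging an odd-order zero}
The following lemma was used in Section \ref{STRATA}. A closely related statement appears in \cite{AANZ}.

\begin{Lemma}
An odd-order zero $z$ can be merged in every component other than those in \eqref{four}.
\end{Lemma}
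{\em Proof:} Punctures play no role here. It does not matter which zero of a given order is $z$, because a component stays connected when one singularity is distinguished \cite{Bo}. We use the classification of components of strata of non-square differentials \cite{MS,La,CM}.
\begin{itemize}
\item The empty strata are $\Q(\emptyset)$, $\Q(1,-1)$, $\Q(4)$ and $\Q(3,1)$.
\item In genus at most two, a stratum with an odd-order zero is connected, except that $\Q(3,3,-1,-1)$ has one hyperelliptic and one non-hyperelliptic component.
\item In genus at least three, each stratum has exactly one non-hyperelliptic component, apart from the exceptional strata $(9,-1)$, $(6,3,-1)$, $(3^3,-1)$, $(12)$, $(9,3)$, $(6,6)$, $(6,3,3)$, $(3^4)$. Each of these has two. If $3D$ is the divisor of zeros, the regular one has $h^0(D)=1$ and the irregular one has $h^0(D)=2$.
\end{itemize}
Every non-square differential with two orders merged lies in the closure of the original stratum. Indeed, the condition $\sum m_jx_j\sim2K_X$ on $(X,x_1,x_2,\dots)$ has codimension at most $g$, while the merged stratum has codimension $g+1$. It remains to reach the correct component.

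In a hyperelliptic component, merge $z$ with its conjugate at a Weierstrass point. For the other component of $\Q(3,3,-1,-1)$, start from $\Q(3,2,-1)$, whose elements are not invariant under the hyperelliptic involution. In the remaining strata of genus at most two, we only need a nonempty merged stratum. Any choice of $z'$ works, except in $\Q(5,-1)$, $\Q(4,1,-1)$, $\Q(1,1,-1,-1)$ and $\Q(3,1,1,-1)$. In the last two, merge $z$ with a simple zero. In a non-exceptional stratum of genus at least three, start from a generic point of a non-hyperelliptic component of the merged stratum.

Next consider an exceptional stratum with at least two odd-order zeros. Merging two of them gives another exceptional stratum. Starting from its regular component, we reach the regular component, by semicontinuity of $h^0$. Suppose instead that we start from an irregular differential. The pencil $|D|$ has no double base point, as that would force $X$ to be hyperelliptic of genus four with $h^0(D)=3$. So its general member is reduced, and our differential lies in the closure of $\Q^{\rm irr}(3^3,-1)$ or $\Q^{\rm irr}(3^4)$. Within this closure, each condition $x_j=x_k$ lowers the dimension by at most one. Hence we reach the irregular component of every intermediate stratum.

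The regular components of $\Q(9,-1)$ and $\Q(6,3,-1)$ remain. Start from a non-square differential with divisor $6w+2z$ outside the hyperelliptic component, where $w=z$ in the first case. Put $D=2w+z$. If $h^0(D)\geq2$, then $K_X\sim D+o$ for some point $o$, and $2w\sim2o$. If $w=o$, the differential is a square. Otherwise $w$ and $z=o$ are distinct Weierstrass points of a hyperelliptic curve, and the differential lies in the hyperelliptic component. Both are excluded, so $h^0(D)=1$, and we reach the regular component. \qed

\begin{thebibliography}{99}

\bibitem{AANZ} P. Apisa, J. Aygun, D. Novikov and A. Zimmer, \textit{The converse of Kra's theorem}. arXiv:2611.35276 (2026).

\bibitem{AW} P. Apisa and A. Wright, \textit{Generalizations of the Eierlegende-Wollmilchsau}. Camb. J. Math. 10 (2022); arXiv:2011.09452.

\bibitem{AEM} A. Avila, A. Eskin and M. M\"oller, \textit{Symplectic and isometric $\SL(2,\R)$-invariant subbundles of the Hodge bundle}. J. Reine Angew. Math. 732 (2017).

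\bibitem{AMY} A. Avila, C. Matheus and J.-C. Yoccoz, \textit{$\SL(2,\R)$-invariant probability measures on the moduli spaces of translation surfaces are regular}. Geom. Funct. Anal. 23 (2013).

\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \textit{Strata of $k$-differentials}. Algebr. Geom. 6 (2019).

\bibitem{Bo} C. Boissy, \textit{Classification of Rauzy classes in the moduli space of Abelian and quadratic differentials}. Discrete Contin. Dyn. Syst. 32 (2012).

\bibitem{CM} D. Chen and M. M\"oller, \textit{Quadratic differentials in low genus: exceptional and non-varying strata}. Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{CHL} W. Couwenberg, G. Heckman and E. Looijenga, \textit{Geometric structures on the complement of a projective arrangement}. Publ. Math. IH\'ES 101 (2005).

\bibitem{DM} P. Deligne and G. D. Mostow, \textit{Monodromy of hypergeometric functions and non-lattice integral monodromy}. Publ. Math. IH\'ES 63 (1986).

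\bibitem{EKZ} A. Eskin, M. Kontsevich and A. Zorich, \textit{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}. Publ. Math. IH\'ES 120 (2014).

\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \textit{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}. Ann. of Math. 182 (2015).

\bibitem{FM} G. Forni and C. Matheus, \textit{An example of a Teichm\"uller disk in genus 4 with degenerate Kontsevich--Zorich spectrum}. arXiv:0810.0023 (2008).

\bibitem{GM} D. Gekhtman and V. Markovic, \textit{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}. J. Anal. Math. 140 (2020).

\bibitem{Kr} I. Kra, \textit{The Carath\'eodory metric on abelian Teichm\"uller disks}. J. Anal. Math. 40 (1981).

\bibitem{La} E. Lanneau, \textit{Connected components of the strata of the moduli spaces of quadratic differentials}. Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

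\bibitem{LS} K. Lin and W. Su, \textit{The Carath\'eodory metric on Teichm\"uller space of genus two surface}. arXiv:2602.09751 (2026).

\bibitem{Mar} V. Markovic, \textit{Carath\'eodory's metrics on Teichm\"uller spaces and L-shaped pillowcases}. Duke Math. J. 167 (2018).

\bibitem{MS} H. Masur and J. Smillie, \textit{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}. Comment. Math. Helv. 68 (1993).

\bibitem{MZ} H. Masur and A. Zorich, \textit{Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials}. Geom. Funct. Anal. 18 (2008).

\bibitem{Tr} R. Trevi\~no, \textit{On the non-uniform hyperbolicity of the Kontsevich--Zorich cocycle for quadratic differentials}. Geom. Dedicata 163 (2013).

\end{thebibliography}
\end{document}
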